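\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[mathscr]{eucal}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\lv}{\mathfrak{l}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\z}{\mathfrak{z}}
\newcommand{\affg}{\widehat{\mathfrak{g}}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\Os}{\mathbb{O}^{\sharp}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\W}{\mathscr{W}}
\DeclareMathOperator{\Spr}{Sp}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sat}{Sat}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}

\newtheorem{Th}{Theorem}[section]
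\newtheorem{Pro}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Co}[Th]{Corollary}
\numberwithin{equation}{section}

\title{Cells and associated varieties of simple affine vertex algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the associated variety of the simple affine vertex algebra for every simple Lie algebra and every level. It is always the closure of a single Jordan class. This proves the conjectures of Shan, Yan and Zhao on these varieties and extends them to the non-simply-laced types. As an application we complete the classification of lisse minimal $W$-algebras begun by Arakawa and Moreau.
\end{abstract}

\maketitle

\section{Introduction}

Let $\g$ be a complex simple Lie algebra, with adjoint group $G$, Cartan subalgebra $\h$, root system $\Delta$, Weyl group $W$ and nilpotent cone $\cN$. We identify $\g$ with $\g^*$ by the invariant form $(~|~)$ for which the highest root $\theta$ has square length $2$. Write $\affg=\g[t,t^{-1}]\oplus\C K\oplus\C D$ for the affine Kac--Moody algebra, and put $a(n)=a\otimes t^n$. The universal affine vertex algebra of level $k$ is denoted by $V^k(\g)$, and its simple graded quotient by $V_k(\g)$.

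Each $b\in V^k(\g)$ has an image $\bar b$ in
\[
V^k(\g)/\g[t^{-1}]t^{-2}V^k(\g)=\C[\g].
\]
The \emph{associated variety} $X_V$ of a graded quotient $V=V^k(\g)/I$ is the common zero set of the polynomials $\bar b$, $b\in I$. It is a closed $G$-stable cone.

Put $\kappa=k+h^\vee$. One has $X_{V_k(\g)}=\g$ if $\kappa\notin\Q_{\ge0}$ \cite{GK}, and $X_{V_k(\g)}=\cN$ if $\kappa=0$ (see \cite{Ar2}). At admissible levels $X_{V_k(\g)}$ is a nilpotent orbit closure \cite{Ar3}. Arakawa and Moreau \cite[Theorem 1.1]{AM1} showed that it is the closure of the minimal orbit $\OO_{min}$ at certain non-admissible integer levels in types $D$ and $E$. Further families, some of them not contained in $\cN$, were found in \cite{AM2,AM3,AFK}, among other works.

Shan, Yan and Zhao conjectured a formula for simply-laced $\g$, first for integer $\kappa>0$ \cite{SYZ1} and then for rational $\kappa>0$ \cite{SYZ2}. The strongest result we know of in this direction is due to Adamovi\'c, Dai and Sun \cite{ADS}. They classify, type by type, the levels for which $X_{V_k(\g)}\subset\cN$. At those levels they also find the variety when $\g$ has rank at most six or is of type $E_7$ or $E_8$.

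In this paper we compute $X_{V_k(\g)}$ for all $\g$ and all $k$, by a uniform argument.

Assume $\kappa\in\Q_{>0}$. For $\alpha\in\Delta$ write
\[
\frac{2\kappa}{(\alpha|\alpha)}=\frac{p_\alpha}{u_\alpha}
\quad\text{in lowest terms, and put}\quad
\alpha^\sharp=u_\alpha\alpha^\vee .
\]
Let $\g^\sharp$ be the simple Lie algebra with Cartan subalgebra $\h^*$ and roots $\alpha^\sharp$. Its Weyl group is $W$. It is the Langlands dual of $\g$ if the denominator of $\kappa$ is prime to the lacing number, and it is isomorphic to $\g$ otherwise. Standard Levi subalgebras $\lv\subset\g$ correspond to standard Levi subalgebras $\lv^\sharp\subset\g^\sharp$.

For $\lambda\in\h^*$ let $\cJ(\lambda)$ be the maximal ideal of $U(\g)$ with infinitesimal character $\lambda$, where the trivial module has infinitesimal character $\rho$. If $\Os$ is a nilpotent orbit of $\g^\sharp$ with neutral element $h^\sharp\in\h^*$, let
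\[
\bd(\Os)=\text{the dense orbit in the associated variety of }\cJ(h^\sharp/2).
\]
This is the covering duality of Gao, Liu, Lo and Shahidi \cite{GLLS}. For integer $k$ it is the Barbasch--Vogan duality. We write $\bd_\lv$ for the same map attached to a Levi subalgebra.

Finally, set
\[
\Delta_k=\{\alpha\in\Delta\mid(\rho|\alpha)\in\kappa\Z\}.
\]
The product of the positive roots in $\Delta_k$ generates an irreducible $W$-module. It is the Springer representation of a nilpotent orbit $\Os_k$ of $\g^\sharp$ with the trivial local system; see \eqref{eq:top}.

\begin{Th}\label{Th:main}
Let $k+h^\vee\in\Q_{>0}$. Choose a standard Levi subalgebra $\m^\sharp$ and a distinguished nilpotent orbit $\Os_\m$ of $\m^\sharp$ contained in $\Os_k$. Then
\[
X_{V_k(\g)}=\overline{G\cdot\bigl(\z(\m)+\bd_\m(\Os_\m)\bigr)},
\qquad
X_{V_k(\g)}\cap\cN=\overline{\bd(\Os_k)},
\]
where $\z(\m)$ is the center of $\m$. In particular, the associated variety of every simple affine vertex algebra is irreducible.
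\end{Th}

If $\g$ is simply laced and $\kappa=p/u$ in lowest terms, then $\Os_k$ is the dense orbit in $\{x\mid(\ad x)^{2p}=0\}$, by \cite[Theorem 4.2.1]{SYZ1}. Thus Theorem \ref{Th:main} proves the conjectures of \cite{SYZ1,SYZ2}.

At the levels of \cite[Theorem 1.1]{AM1} in types $D$ and $E$, the set $\Delta_k$ has a single positive root. So $\Os_k$ is subregular and $\cJ(h^\sharp/2)$ is the Joseph ideal. For another example, let $\g=\mathfrak{sl}_n$ and $n=ap+b$ with $0\le b<p$. Then $X_{V_k(\g)}$ is the closure of the set of conjugates of traceless block diagonal matrices with blocks of sizes $p,\dots,p,b$, each block being a scalar plus a matrix $x$ with $x^u=0$.

The proof goes through a classification of modules. Let $\bW$ be the integral Weyl group of $\Lambda=k\Lambda_0+\hat\rho$. Let $\xi$ be the dominant element of $\bW\Lambda$, and $w_\xi$ the longest element of its stabilizer $\bW_\xi$. Write $L[\nu]$ for the simple $\affg$-module of highest weight $\nu-\hat\rho$.

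\begin{Th}\label{Th:cell}
Let $k+h^\vee\in\Q_{>0}$, and let $w\in\bW$ be longest in $w\bW_\xi$. Then $L[w\xi]$ is a $V_k(\g)$-module if and only if $w$ lies in the Kazhdan--Lusztig left cell of $w_\xi$.
\end{Th}

A description by this left cell was proposed in \cite{SYZ3}, for simply-laced $\g$ and integer $k$ with $\Os_k$ distinguished. See \cite{Jin} for type $D$ at level $-1$.

Our application concerns the simple minimal $W$-algebra $\W_k(\g,f_\theta)$. Recall that a vertex algebra is \emph{lisse} if its associated variety is a point. The lisse levels were found in \cite[Theorem 7.1]{AM1} outside types $A$ and $G_2$.

\begin{Th}\label{Th:min}
\begin{enumerate}
\item Let $\g$ be of type $A_l$, $l\ge2$, or $G_2$. Then $\W_k(\g,f_\theta)$ is lisse if and only if either $\g$ is of type $A_2$ and $k$ is admissible with denominator $2$, or $\g$ is of type $G_2$ and $k$ is admissible with denominator $3$.
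\item The equality $X_{V_k(\g)}=\overline{\OO_{min}}$ holds exactly in the following cases:
\begin{itemize}
\item type $A_1$, with $k=-2$ or $k$ admissible and not an integer;
\item types $A_2$, $B_3$, $C_l$ $(l\ge2)$, $F_4$, with $k$ admissible of denominator $2$;
\item type $G_2$, with $k$ admissible of denominator $3$;
\item type $D_l$ $(l\ge4)$, with $k=-2,-1$;
\item types $E_6$, $E_7$, $E_8$, with $k\in\Z$ and $-h^\vee/6-1\le k\le-1$.
\end{itemize}
\end{enumerate}
\end{Th}

So Conjectures 2 and 4 of \cite{AM1} hold after two corrections. The integer levels for $G_2$ must be removed from both. Type $B_3$ must be added to Conjecture 2, as is implicit in \cite[Theorem 7.1]{AM1}. For $k\notin\Z_{\ge0}$, the cases not treated in \cite{AM1} also lie in the range covered by \cite{ADS}.

Here is the plan of the proof. The numerator of a character is a linear form on a cell module of $\bW$, a viewpoint used for the subregular cell in \cite{BKK}. We prove Theorem \ref{Th:cell} by restricting modules to Levi factors of parahoric subalgebras, where the theory of primitive ideals applies. The same restriction bounds $X_V\cap\cN$ from below, and a Taylor expansion of the numerator bounds it from above. These bounds are modelled on the computation of wavefront sets for $p$-adic groups \cite{BM,Ok,CMO}; see \cite{GW} for covering groups. Points outside $\cN$ are reduced to nilpotent points of Levi subalgebras by parabolic Wakimoto homomorphisms. These homomorphisms were applied to associated varieties in \cite{AFK,ADS}.

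Until Section \ref{sec:min} we assume $\kappa\in\Q_{>0}$.

\section{Nilpotent orbits, primitive ideals and cells}\label{sec:cells}

This section collects the known results that we use.

\subsection{Springer representations}
Nilpotent orbits are ordered by inclusion of closures. For an orbit of a reductive subalgebra, $\Sat$ denotes the orbit of the ambient algebra that contains it. For an orbit of a Levi subalgebra, $\Ind$ denotes Lusztig--Spaltenstein induction. The Weyl group of a subalgebra $\mathfrak a$ is $W(\mathfrak a)$.

We write $j$ for truncated induction, which is transitive. The representation $j_{W'}^W\sgn$ is generated by the product of the positive roots of $W'$.

Let $\Spr(\OO)$ be the Springer representation of $\OO$ with the trivial local system, normalized by $\Spr(0)=\sgn$. It first occurs in $S(\h)$ in degree $\dim\cB_e$, where $\cB_e$ is the Springer fiber of $e\in\OO$. The \emph{support} of an irreducible representation of $W$ is the orbit attached to it by the Springer correspondence.

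\begin{itemize}
\item[(S1)] $H^*(\cB_e)$ contains $\Spr(\OO)$, and all its constituents have support $\ge\OO$. If $e$ lies in a Levi subalgebra $\lv$, then $H^*(\cB_e)\cong\Ind_{W(\lv)}^WH^*(\cB_e^\lv)$ \cite{BoM,Lu3}.
\item[(S2)] $\Spr(\Ind\OO)=j_{W(\lv)}^W\Spr(\OO)$ for every nilpotent orbit $\OO$ of $\lv$ \cite{LS}. In particular, an even orbit with neutral element $h$ has Springer representation $j_{W_h}^W\sgn$, where $W_h$ is the stabilizer of $h$.
\end{itemize}

\subsection{Cells}
For the moment let $\bW$ be any finite or affine Weyl group. Let
\[
C_w=\sum_{z\le w}P_{z,w}(1)\,z\in\C\bW
\]
be the Kazhdan--Lusztig basis. Its structure constants are nonnegative. The identity is the largest element for the preorders $\le_L,\le_R,\le_{LR}$; thus $\C\bW C_w$ lies in the span of the $C_z$ with $z\le_Lw$. The module of a left cell $\Gamma$ is denoted by $[\Gamma]$. For a standard parabolic subgroup $\bW_J$, write $w=w_Jw^J$ with $w_J\in\bW_J$ and $w^J$ shortest in $\bW_Jw$.

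\begin{itemize}
\item[(C1)] If $z\le_Lw$ and $z\sim_{LR}w$, then $z\sim_Lw$. One has $w\sim_{LR}w^{-1}$. A left cell and a right cell in the same two-sided cell intersect \cite[I, II]{Lu2}.
\item[(C2)] One has $w\le_Rw_J$. If $z\le_Rw$, then $z_J\le_Rw_J$ in $\bW_J$ \cite{Ge}.
\end{itemize}

\begin{Lem}\label{Lem:act}
Let $\Gamma$ be the left cell of $w$. Then $C_x[\Gamma]\ne0$ if and only if $w\le_{LR}x$. If this holds and $x\in\bW_J$, then some $z\in\Gamma$ satisfies $z_J\le_Rx$ in $\bW_J$.
\end{Lem}

\begin{proof}
If $C_x[\Gamma]\ne0$, then $z\le_Rx$ for some $z\in\Gamma$. This gives $w\le_{LR}x$, and the last assertion follows from (C2).

Conversely, positivity shows that $\{x\mid C_x[\Gamma]=0\}$ is a lower set for $\le_{LR}$. It does not contain the Duflo involution $d\sim_Rw$, because $C_w$ occurs in $C_dC_w$. So it contains no $x\ge_{LR}w$.
\end{proof}

Suppose that the group is finite. An irreducible representation $\phi$ \emph{belongs} to the two-sided cell in whose module it occurs. Then $C_x\phi\ne0$ for some $x$ in that cell. The representations belonging to one cell form a family \cite{Lu1}. Let $\phi^{sp}$ be the special member of the family of $\phi$, and put
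\[
\phi^\dagger=(\phi\otimes\sgn)^{sp},\qquad\text{so that}\qquad\phi^{\dagger\dagger}=\phi^{sp}.
\]
In our normalization $\sgn$ belongs to the cell $\{1\}$. If $\phi$ belongs to the cell of $x$, then $\phi^\dagger$ first occurs in $S(\h)$ in degree $a(x)$, where $a$ is Lusztig's function. If moreover $x$ is the longest element of a standard parabolic subgroup $W'$, then $\phi^\dagger$ is the truncated induction of the sign representation of $W'$.

\subsection{Primitive ideals}
The following facts hold for any reductive Lie algebra; see \cite{Jan,BV,Jos}. Let $L$ be the simple module of highest weight $\lambda-\rho$, and let $W_{[\lambda]}$ be the integral Weyl group. The \emph{label} of $L$ is the longest $x\in W_{[\lambda]}$ for which $x^{-1}\lambda$ is dominant.

\begin{itemize}
\item[(P1)] If $\phi$ belongs to the cell of $x$, the associated variety of $\Ann L$ is the closure of the orbit with Springer representation $j_{W_{[\lambda]}}^W\phi^{sp}$. This orbit weakly increases when $x$ decreases for $\le_{LR}$.
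\item[(P2)] If $E$ is finite-dimensional, all composition factors of $L\otimes E$ have labels $\ge_Rx$.
\item[(P3)] Parabolic induction of a simple highest weight module replaces the orbit of its annihilator by the induced orbit.
\end{itemize}

By (P1), the dense orbit in the associated variety of $\cJ(\lambda)$ has Springer representation
\begin{equation}\label{eq:max}
j_{W_{[\lambda]}}^W\Bigl(\bigl(j_{W_\lambda}^{W_{[\lambda]}}\sgn\bigr)^\dagger\Bigr).
\end{equation}
By (P3) and the maximality of $\cJ(\lambda)$, every nilpotent orbit $\Os$ of $\lv^\sharp$ satisfies
\begin{equation}\label{eq:indle}
\bd(\Sat\Os)\le\Ind\bd_\lv(\Os).
\end{equation}

Exchanging $\g$ and $\g^\sharp$ in the definition of $\bd$ gives a map $\bd^\sharp$ from nilpotent orbits of $\g$ to those of $\g^\sharp$. The situation is symmetric. Indeed, applying our construction to $\g^\sharp$, at a level with the same denominator, gives the same integers $u_\alpha$ and returns $\g$.

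\subsection{The integral Weyl group}
From now on $\bW$ is the integral Weyl group of $\Lambda=\kappa\Lambda_0+\rho$, a subgroup of the Weyl group $\widehat W$ of $\affg$. A real root $\alpha+n\delta$ is integral if and only if $u_\alpha$ divides $n$. Hence
\[
\bW=W\ltimes Y,\qquad Y=\text{the root lattice of }\g^\sharp .
\]
Lusztig's bijection between two-sided cells and nilpotent orbits attaches an orbit $\Os(w)$ of $\g^\sharp$ to each $w\in\bW$.

\begin{itemize}
\item[(L1)] One has $z\le_{LR}w$ if and only if $\Os(z)\le\Os(w)$ \cite{Bez}. The Springer fiber of $\Os(w)$ has dimension $a(w)$, and every two-sided cell meets a finite standard parabolic subgroup \cite[IV, Theorem 4.8]{Lu2}. Every left cell contains an element $w$ that is shortest in $Ww$, by \cite{LX} and (C1).
\end{itemize}

A simple $\bW$-module $M$ is finite-dimensional and semisimple over $Y$. Let $\chi:Y\to\C^*$ be a weight of $M$. Let $\g^\sharp_\chi\subset\g^\sharp$ be the reductive subalgebra of maximal rank whose roots are the $\alpha^\sharp$ with $\chi(\alpha^\sharp)=1$. Take an irreducible $W(\g^\sharp_\chi)$-constituent of $M_\chi\otimes\sgn$, and let $\Os(M)$ be the saturation of its support. By Clifford theory this orbit does not depend on the choices.

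\begin{itemize}
\item[(L2)] If $C_xM\ne0$, then $\Os(x)\ge\Os(M)$. Equality holds for some $x$ with $C_xM\ne0$.
\end{itemize}

This is the specialization at $q=1$ of results of Lusztig, as follows. For the extended affine Weyl group, \cite[III, Theorem 3.4]{Lu2} gives a cell-preserving bijection from the simple modules of the asymptotic algebra to those of the group. It sends each module to one of its composition factors. By \cite[IV, Theorems 4.2 and 4.8]{Lu2}, the modules of the asymptotic algebra attached to the cell of $e$ have the same composition factors as Kato's standard modules attached to $e$ \cite{Kat}. Such a standard module has one factor $M$ with $e\in\Os(M)$, and its other factors have larger orbits. Every simple module arises as such an $M$. Descending induction on the orbit now identifies the cell of $M$ with that of $\Os(M)$. The statement passes to $\bW$ by restriction.

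We view $\alpha+n\delta$ as the affine function $y\mapsto(\alpha+n\delta)(D+y)$ on $\h_{\mathbb R}$. For $y\in\h_\Q$, let $\g_y\subset\g$ be the reductive subalgebra containing $\h$ with roots $\{\alpha\mid\alpha(y)\in\Z\}$. We identify the stabilizer $\bW_y$ with its image in $W$, which is generated by the $s_\alpha$ with $\alpha(y)\in u_\alpha\Z$.

This group is the integral Weyl group of the weight $\kappa y$ of $\g_y$, and also that of the weight $y$ of $\g^\sharp$. So by (P1) an irreducible representation $\phi$ of $\bW_y$ defines two nilpotent orbits:
\[
\OO(y,\phi)=\Sat\Spr^{-1}\bigl(j_{\bW_y}^{W(\g_y)}\phi^{sp}\bigr)\subset\g,
\qquad
\Os(y,\phi)=\Spr^{-1}\bigl(j_{\bW_y}^{W}\phi^\dagger\bigr)\subset\g^\sharp .
\]
They depend only on the $\bW$-conjugacy class of $(y,\phi)$. We can therefore always move $y$ into the closed fundamental alcove $\mathbf A$ of $\bW$, where $\bW_y$ is a standard parabolic subgroup.

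\begin{Lem}\label{Lem:types}
\begin{enumerate}
\item If $y\in\mathbf A$ and $\phi$ belongs to the cell of $x\in\bW_y$, then $\Os(y,\phi)=\Os(x)$.
\item If $\phi$ occurs in a simple $\bW$-module $M$, then $\Os(y,\phi)\ge\Os(M)$.
\item Let $h\in\h$ be a neutral element for an orbit $\OO\subset\cN$. Put $y=h/2$ and $\tau=j_{W_h}^{\bW_y}\sgn$. Then $\OO(y,\tau)=\OO$ and $\Os(y,\tau)=\bd^\sharp(\OO)$.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) Let $Y$ act trivially on $M=\Spr(\Os(y,\phi))\otimes\sgn$. Then $M$ contains $\phi^\dagger\otimes\sgn$, which belongs to the cell of $x$. So $\Os(x)\ge\Os(M)=\Os(y,\phi)$ by (L2). Both orbits have Springer fibers of dimension $a(x)$, so they are equal.

(2) This follows from (1) and (L2).

(3) The subgroup $W_h$ is parabolic in $\bW_y$, so $\tau$ is special. An $\mathfrak{sl}_2$-triple with neutral element $h$ lies in $\g_y$ and is even there. Now apply (S2) to $\g_y$ and \eqref{eq:max} to $\g^\sharp$.
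\end{proof}

\section{Simple modules in the vacuum block}\label{sec:block}

Put $\Omega=\bW\Lambda=\bW\xi$. The stabilizer of $\Lambda$ in $\widehat W$ is generated by the reflections in the roots $\alpha+n\delta$ with $(\rho|\alpha)+n\kappa=0$. It lies in $\bW$ and projects isomorphically onto the Weyl group of $\Delta_k$. So Lemma \ref{Lem:types}(1) shows that $\Os_k$ exists and that
\begin{equation}\label{eq:top}
\Os_k=\Os(w_\xi).
\end{equation}
Write $\bar\nu=\nu|_\h$. Every $\nu\in\widehat W\Lambda$ satisfies
\begin{equation}\label{eq:norm}
|\bar\nu|^2+2\kappa\,\nu(D)=|\rho|^2 .
\end{equation}
Hence, for any $y\in\h_{\mathbb R}$, only finitely many such $\nu$ have $\nu(D+y)$ above a given bound.

Let $\mathcal D$ be the set of $g\in\widehat W$ that send positive integral roots to positive roots. If $A$ is the closed fundamental alcove of $\widehat W$, the alcoves $g^{-1}A$, $g\in\mathcal D$, tile $\mathbf A$. The orbit $\widehat W\Lambda$ is the disjoint union of the sets $g\Omega$, $g\in\mathcal D$. Let $\cO_g$ consist of the modules in the category $\cO$ of $\affg$ whose simple subquotients have the form $L[\nu]$, $\nu\in g\Omega$. All quotients of $V^k(\g)$ lie in $\cO_1$.

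Call $w\in\bW$ a \emph{label} if it is longest in $w\bW_\xi$, or equivalently if $w\le_Lw_\xi$. The \emph{labels of} $M\in\cO_g$ are the labels $w$ such that $L[gw\xi]$ is a subquotient of $M$. The \emph{numerator} of $M$ is the function $c_M$ on $g\Omega$ defined by
\[
\ch M=\sum_\nu c_M(\nu)\ch M[\nu],
\]
where $M[\nu]$ is the Verma module covering $L[\nu]$.

Identify $\C\Omega$ with $\C\bW C_{w_\xi}$ by $z\xi\mapsto zC_{w_\xi}$. The $C_w$, with $w$ a label, form a basis of this space. Let $c_w$ be the dual linear forms. The character formula of Kashiwara and Tanisaki \cite[Theorem 1.1]{KT} says that
\begin{equation}\label{eq:KT}
c_{L[gw\xi]}=g\,c_w\qquad(g\in\mathcal D,\ w\text{ a label}).
\end{equation}

Let $e_i,f_i$ be the Chevalley generators of $\affg$. Let $T_iM$ be the cokernel of the localization map $M\to M[f_i^{-1}]$, twisted by the Tits lift of $s_i$. This is Arkhipov's twisting functor.

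\begin{Lem}\label{Lem:twist}
\begin{enumerate}
\item Let $M\in\cO_g$, and define $g'\in\mathcal D$ by $g'\Omega=s_ig\Omega$. Then $T_iM\in\cO_{g'}$, and each label of $T_iM$ is $\ge_L$ some label of $M$.
\item Let $\mathcal C$ be a class of simple objects of the categories $\cO_g$. Suppose that, for $L\in\mathcal C$, all simple subquotients of all $T_iL$ are in $\mathcal C$. If $w$ is a label with $L[w\xi]\in\mathcal C$, then $L[gz\xi]\in\mathcal C$ for all $g\in\mathcal D$ and all labels $z\ge_Lw$.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) Dividing $M$ by its $f_i$-torsion does not change $T_iM$. So assume that $f_i$ acts injectively. Each $\alpha_i$-string of $M$ is then free over $\C[f_i]$, of finite rank by \eqref{eq:norm}. Therefore
\[
\ch M=\frac{\ch(M/f_iM)}{1-e^{-\alpha_i}},\qquad
\ch T_iM=\frac{e^{-\alpha_i}\,s_i\ch(M/f_iM)}{1-e^{-\alpha_i}},
\]
which means that $c_{T_iM}=s_ic_M$.

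If $g^{-1}\alpha_i$ is not integral, then $g'=s_ig$, and the labels are unchanged by \eqref{eq:KT}. Otherwise $g'=g$ and $s_ig=gs$ for a simple reflection $s$ of $\bW$. In that case $(sc_w)(C_z)\ne0$ forces $w\le_Lz$.

(2) Any two alcoves in $\mathbf A$ are joined by a gallery that crosses only non-integral walls. So the set $Z$ of labels $z$ with $L[gz\xi]\in\mathcal C$ does not depend on $g$.

Every simple reflection $s$ of $\bW$ has the form $g^{-1}s_ig$ with $g\in\mathcal D$. Let $z\in Z$. If $f_i$ is locally nilpotent on $L[gz\xi]$, then $sc_z=-c_z$. If not, then $gsc_z$ is the numerator of $T_iL[gz\xi]$. In both cases $sc_z$ vanishes on $C_{z'}$ for all labels $z'\notin Z$. So these $C_{z'}$ span a left ideal, which is the assertion.
\end{proof}

\begin{Lem}\label{Lem:up}
Let $V$ be a quotient of $V^k(\g)$, and let $w$ be a label. If $L[w\xi]$ is a $V$-module, then so is $L[gz\xi]$ for all $g\in\mathcal D$ and all labels $z\ge_Lw$.
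\end{Lem}

\begin{proof}
Write $V=V^k(\g)/I$, and let $\mathcal I$ be the span of the modes of elements of $I$. By the commutator formula, $\mathcal I$ is stable under $\ad\affg$, and $\ad e_i$, $\ad f_i$ are locally nilpotent on it. So the Tits automorphisms preserve $\mathcal I$.

Let $M$ be a smooth module killed by $\mathcal I$. Then $M[f_i^{-1}]$ is smooth. For $b\in\mathcal I$ and $m\ge0$ we have $f_i^nb\in\sum_{j\ge m}\mathcal If_i^j$ when $n$ is large. Hence $b$ kills $f_i^{-m}M$. Thus $T_i$ preserves $V$-modules, and Lemma \ref{Lem:twist}(2) applies.
\end{proof}

Let $y\in\mathbf A$ be rational, with $\bW_y=\bW_J$. Choose $g\in\mathcal D$ with $gy\in A$. The centralizer of $D+gy$ in $\affg$ is a standard Levi subalgebra. Up to its center it is $\g_{gy}$, which is $W$-conjugate to $\g_y$.

The top eigenspace $L[gw\xi]_{top}$ of $D+gy$ is a simple highest weight module over this Levi subalgebra. Identify its integral Weyl group with $\bW_J$ by means of $g$. If $w$ is a label, then
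\begin{equation}\label{eq:toplabel}
L[gw\xi]_{top}\ \text{ has label }\ w_J .
\end{equation}
Indeed, $w^J\xi$ is dominant for $\bW_J$, and $w$ is longest in its coset.

By a \emph{loop module} we mean a $\affg$-module $E[t,t^{-1}]$ of level zero, where $E$ is a finite-dimensional $\g$-module and $D$ acts by $t\partial_t$ plus a constant.

\begin{Lem}\label{Lem:loop}
Let $z,w$ be labels and $F$ a loop module. If $L[z\xi]$ is a subquotient of $L[w\xi]\otimes F$, then $z\ge_{LR}w$.
\end{Lem}

\begin{proof}
Let $\mathcal C$ be the class of simple modules $L\in\cO_g$, $g\in\mathcal D$, with the following property: $L$ is a subquotient of $N\otimes F$ for some $N\in\cO_g$ whose labels are all $\ge_Lw$. We check the hypothesis of Lemma \ref{Lem:twist}(2).

Localization is exact. Since $F$ is integrable, $(N\otimes F)[f_i^{-1}]=N[f_i^{-1}]\otimes F$, and $F$ is isomorphic to its Tits twist. Let $L'$ be a simple subquotient of $T_iL$. Then either $L'$ is a subquotient of $T_iN\otimes F$, or the untwisted $L'$ is a subquotient of $N\otimes F$. In the first case $L'\in\mathcal C$ by Lemma \ref{Lem:twist}(1). In the second case both $e_i$ and $f_i$ are locally nilpotent on $L'$. So $L'$ is isomorphic to its twist and $g^{-1}\alpha_i$ is integral, and again $L'\in\mathcal C$.

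By (L1), choose $x\sim_{LR}z$ in a finite $\bW_J$. By Lemma \ref{Lem:act}, choose $z'\sim_Lz$ with $z'_J\le_Rx$. Take $y$ and $g$ as above for this $J$. Then $L[gz'\xi]\in\mathcal C$; let $N$ be as in the definition of $\mathcal C$.

The eigenspaces of $D+gy$ on $F$ are finite-dimensional. Each eigenspace on $N$ has a finite filtration whose factors are quotients of modules $L[gw'\xi]_{top}\otimes E$, with $w'$ a label of $N$ and $E$ finite-dimensional. Hence $L[gz'\xi]_{top}$ is a subquotient of a module of this form. By (P2) and \eqref{eq:toplabel} we get $z'_J\ge_Rw'_J$. Altogether,
\[
z\sim_{LR}x\ge_Rz'_J\ge_Rw'_J\ge_Rw'\ge_Lw .\qedhere
\]
\end{proof}

If a label $w$ is shortest in $Ww$, then $\overline{w\xi}$ is regular dominant integral. So $L[w\xi]$ is $\g$-integrable. By (L1), every left cell of labels contains such an element.

\begin{Pro}\label{Pro:ann}
Let $w$ be a label such that $N=L[w\xi]$ is $\g$-integrable, and put $V=V^k(\g)/\Ann N$. Then all labels of $V$ are $\ge_{LR}w$. Moreover, $N$ is a quotient of $V\otimes F$ for some loop module $F$.
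\end{Pro}

\begin{proof}
Let $E$ be the top $D$-eigenspace of $N$. For $v\in E$ define operators $v_n:V\to N$ by
\[
\sum_nv_nb\,\zeta^{-n}=e^{\zeta L_{-1}}Y_N(b,-\zeta)v .
\]
This is the intertwining operator obtained from $Y_N$ by skew-symmetry. Since $\g[t]t$ kills $E$, we have $[a(m),v_n]=(av)_{m+n}$. So $b\otimes vt^n\mapsto v_nb$ is a homomorphism $V\otimes F\to N$, with $F=E[t,t^{-1}]$. It is nonzero, hence surjective.

Transposition gives a homomorphism $N^*\otimes F\to V^*$ of restricted duals. The orthogonal of its image is the ideal $\{b\in V\mid Y_N(b,\zeta)E=0\}$. The vectors of $N$ killed by an ideal form a submodule, so this ideal kills $N$ and is zero. Thus the transposed map is surjective.

Twist it by the Chevalley involution. We find that a module with the same character as $V$ is a quotient of $N\otimes F'$, where $F'$ is a loop module. Now apply Lemma \ref{Lem:loop}.
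\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:cell}]
Let $w_1$ be the label of $V_k(\g)$, and suppose that $L[w\xi]$ is a $V_k(\g)$-module. Choose $w'\sim_Lw$ with $N=L[w'\xi]$ integrable over $\g$. By Lemma \ref{Lem:up}, $N$ is a $V_k(\g)$-module. So $V^k(\g)/\Ann N=V_k(\g)$.

The first assertion of Proposition \ref{Pro:ann} gives $w_1\ge_{LR}w'$. The second, together with Lemma \ref{Lem:loop}, gives $w'\ge_{LR}w_1$. Hence $w\sim_{LR}w_1$.

Since $w_1\le_Lw_\xi$, Lemma \ref{Lem:up} shows that $L[z\xi]$ is a $V_k(\g)$-module for every $z\sim_Lw_\xi$. In particular $w_\xi\sim_{LR}w_1\sim_{LR}w$. Therefore $w\sim_Lw_\xi$ by (C1).
\end{proof}

\section{Nilpotent points of associated varieties}\label{sec:nilp}

In this section $V=V^k(\g)/I$ is a nonzero quotient of $V^k(\g)$.

\begin{Pro}\label{Pro:upper}
If a nilpotent orbit $\OO$ lies in $X_V$, then $\bd^\sharp(\OO)\ge\Os(w)$ for some label $w$ of $V$.
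\end{Pro}

\begin{proof}
Let $(e,h,f)$ be an $\mathfrak{sl}_2$-triple with $f\in\OO$ and $h\in\h$. Let $H_f$ be the quantized Drinfeld--Sokolov reduction. By \cite[Section 4]{Ar3}, it is exact on $\g$-integrable modules in $\cO$, and $H_f(V)\ne0$ because $f\in X_V$.

Let $\Omega^+$ be the set of $\nu\in\Omega$ with $\bar\nu$ regular dominant. Let $E_\nu$ be the simple $\g$-module of highest weight $\bar\nu-\rho$. The reduction of the Weyl module of highest weight $\nu-\hat\rho$ has character
\[
q^{-\nu(D)}\tr_{E_\nu}(q^{-h/2})\,\ch\W^k(\g,f);
\]
see \cite{KRW,Ar3}. By \eqref{eq:norm}, its lowest degree tends to infinity with $|\bar\nu|$.

Every $\g$-integrable module in $\cO_1$ has an increasing filtration whose factors are quotients of Weyl modules. So, by exactness, a given coefficient of $\ch H_f(M)$ is additive in $M$, and it vanishes when all $D$-eigenvalues of $M$ are sufficiently negative. It follows that
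\begin{equation}\label{eq:DS}
\ch H_f(V)=\ch\W^k(\g,f)\sum_{\nu\in\Omega^+}c_V(\nu)\,q^{-\nu(D)}\tr_{E_\nu}(q^{-h/2}).
\end{equation}

The number $|c_V(\nu)|$ is bounded by a constant times the coefficient of $q^{-\nu(D)}$ in $\prod_{n\ge1}(1-q^n)^{-2\dim\g}$. By \eqref{eq:norm}, it grows at most exponentially in $|\bar\nu|$. Hence the series
\[
\Psi(\eta)=\sum_{\nu\in\Omega}c_V(\nu)e^{\nu(\eta)},\qquad
\Theta(\varepsilon,z)=\sum_{\nu\in\Omega^+}c_V(\nu)e^{\varepsilon\nu(D)}\tr_{E_\nu}(e^z)
\]
define holomorphic functions of $\eta=\varepsilon D+z+cK$, for $\operatorname{Re}\varepsilon>0$, $z\in\h$ and $c\in\C$. As $c_V$ is $W$-anti-invariant, Weyl's formula gives
\[
\Psi(\eta)=e^{c\kappa}\,\Theta(\varepsilon,z)\prod_{\alpha>0}\bigl(e^{\alpha(z)/2}-e^{-\alpha(z)/2}\bigr).
\]

Put $y=h/2$. By \eqref{eq:DS} there is a real $\varepsilon>0$ with $\Theta(\varepsilon,\varepsilon y)\ne0$. The lowest Taylor term of $\Psi$ at $\eta_0=\varepsilon(D+y)$ is then a nonzero multiple of
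\[
\prod_{\alpha>0,\ \alpha(h)=0}\alpha .
\]
The group $\bW_y$ fixes $\eta_0$, so taking the Taylor term of this degree is $\bW_y$-equivariant. Therefore the $\bW_y$-module generated by $c_V$ contains $\tau=j_{W_h}^{\bW_y}\sgn$.

Conjugate $(y,\tau)$ so that $y\in\mathbf A$. Some $C_x$, with $x$ in the cell of $\tau$, acts nontrivially on $\C\bW c_V$. It then acts nontrivially on $\C\bW c_w$ for some label $w$ of $V$. This forces $w\le_{LR}x$. Finally, $\Os(x)=\bd^\sharp(\OO)$ by Lemma \ref{Lem:types}(1) and (3).
\end{proof}

For the opposite bound we use the standard relation between $X_V$ and the twisted Zhu algebras of $V$.

\begin{Lem}\label{Lem:symbol}
Let $y\in A$ be rational. Let $J\subset U(\g_y)$ be the common annihilator of the top $(D+y)$-eigenspaces of a family of simple highest weight $V$-modules. Then the associated variety of $J$ lies in $X_V\cap\g_y$.

In particular, $\dim(X_V\cap\h)$ is at least the dimension of the Zariski closure of $\{\bar\nu\mid\nu\in\Omega,\ L[\nu]\text{ is a $V$-module}\}$.
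\end{Lem}

\begin{proof}
Let $b\in I$ have degree $n$ and $\h$-weight $\mu$. If $\mu(y)\notin\Z$, then $\bar b$ vanishes on $\g_y$.

Otherwise one mode of $b$ commutes with $D+y$. It is a sum of products of at most $n$ currents. Products of exactly $n$ currents come only from the monomials $a_1(-1)\cdots a_n(-1)$ in $b$. Move the factors of positive $(D+y)$-degree to the right. We see that the mode acts on top eigenspaces by an element of $U(\g_y)$ of filtration degree at most $n$, whose symbol in degree $n$ is $\bar b|_{\g_y}$. This element lies in $J$.

For the last assertion, take $y$ in the interior of $A$, so that $\g_y=\h$.
\end{proof}

\begin{Pro}\label{Pro:lower}
Let $w$ be a label such that $L[w\xi]$ is a $V$-module. If $\Os(y,\phi)\ge\Os(w)$, then $\OO(y,\phi)\subset X_V$.
\end{Pro}

\begin{proof}
We may assume that $y\in\mathbf A$ and $\bW_y=\bW_J$. Let $\phi$ belong to the cell of $x\in\bW_J$. By Lemma \ref{Lem:types}(1) and (L1) we have $w\le_{LR}x$. So Lemma \ref{Lem:act} gives $z\sim_Lw$ with $z_J\le_Rx$ in $\bW_J$.

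Choose $g\in\mathcal D$ with $gy\in A$. By Lemma \ref{Lem:up}, $L[gz\xi]$ is a $V$-module. By \eqref{eq:toplabel} and (P1), the associated variety of $\Ann L[gz\xi]_{top}$ meets $\OO(y,\phi)$. Lemma \ref{Lem:symbol} finishes the proof.
\end{proof}

The two bounds force $\bd$ and $\bd^\sharp$ to be adjoint. Order reversal and compatibility with induction for $\bd$ are due to Gao, Liu, Lo and Shahidi \cite{GLLS}; see \cite{GW} for related results. We give a uniform proof of what we need.

\begin{Th}\label{Th:dual}
Let $\OO\subset\g$ and $\Os\subset\g^\sharp$ be nilpotent orbits.
\begin{enumerate}
\item $\Os\le\bd^\sharp(\OO)$ if and only if $\OO\le\bd(\Os)$.
\item If $\Os=\Sat\Os_\m$, with $\Os_\m$ distinguished in a standard Levi subalgebra $\m^\sharp$, then $\bd(\Os)=\Ind\bd_\m(\Os_\m)$.
\end{enumerate}
\end{Th}

\begin{proof}
The statement depends only on the denominator of $\kappa$. We may therefore take the numerator so large that $\Lambda$ is regular. Then every element of $\bW$ is a label.

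Choose $w$ such that $\Os(w)=\Os$ and $N=L[w\xi]$ is $\g$-integrable. Put $V=V^k(\g)/\Ann N$. Propositions \ref{Pro:ann}, \ref{Pro:upper}, \ref{Pro:lower} and Lemma \ref{Lem:types}(3) give
\begin{equation}\label{eq:iff}
\OO\subset X_V\iff\bd^\sharp(\OO)\ge\Os .
\end{equation}
Since $X_V$ is closed and $\Os$ is arbitrary, $\bd^\sharp$ reverses order.

Write $\Os=\Sat\Os_\m$ as in (2). We claim that
\begin{equation}\label{eq:claim}
\Ind\bd_\m(\Os_\m)\subset X_V .
\end{equation}
Let $e\in\Os_\m$ have neutral element $2\lambda\in\h^*$. Distinguished orbits are even, so $\langle\lambda,\alpha^\sharp\rangle\in\Z$ for all roots $\alpha$ of $\m$. Choose $y$ in the coweight lattice of $\g$ with
\[
p_\alpha\,\alpha(y)\equiv\langle\lambda,\alpha^\sharp\rangle\pmod{u_\alpha}
\qquad\text{for all simple roots $\alpha$ of $\m$.}
\]
Then $\g_y=\g$, and $\lambda-\kappa y$ is an integral weight for $\m$. So the integral Weyl group of $\lambda$ in $\m$ is $W'=\bW_y\cap W(\m)$. This is a parabolic subgroup of $\bW_y$.

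Put $\tau=j_{W(\m)_\lambda}^{W'}\sgn$. By (S2) and \eqref{eq:max},
\[
\Spr(\Os_\m)=j_{W'}^{W(\m)}\tau,\qquad
\Spr\bigl(\bd_\m(\Os_\m)\bigr)=j_{W'}^{W(\m)}\tau^\dagger .
\]
The representations $\tau\otimes\sgn$ and $\tau^\dagger$ lie in one family. Families are compatible with truncated induction from parabolic subgroups \cite[Chapter 4]{Lu1}. Hence $\Ind_{W'}^{\bW_y}(\tau\otimes\sgn)$ has a constituent $\phi$ with $\phi^{sp}=j_{W'}^{\bW_y}\tau^\dagger$. By (S2),
\[
\OO(y,\phi)=\Ind\bd_\m(\Os_\m).
\]

On the other hand, (S1) and Mackey's formula show that the restriction of $H^*(\cB_e)$ to $\bW_y$ contains $\Ind_{W'}^{\bW_y}\tau$. So $\phi$ occurs in $E\otimes\sgn$ for some irreducible $W$-module $E$ with support $\ge\Os$. Lemma \ref{Lem:types}(2) gives $\Os(y,\phi)\ge\Os$. Now Proposition \ref{Pro:lower} proves \eqref{eq:claim}.

By \eqref{eq:indle}, \eqref{eq:claim} and \eqref{eq:iff}, we have $\bd^\sharp\bd(\Os)\ge\Os$. By symmetry, $\bd$ also reverses order and $\bd\bd^\sharp(\OO)\ge\OO$. These four properties give (1).

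Finally, (1), \eqref{eq:iff} and \eqref{eq:claim} give $\Ind\bd_\m(\Os_\m)\le\bd(\Os)$. Together with \eqref{eq:indle}, this proves (2).
\end{proof}

\begin{Co}\label{Co:nilp}
For every nonzero quotient $V$ of $V^k(\g)$,
\[
X_V\cap\cN=\bigcup_{w\text{ a label of }V}\overline{\bd(\Os(w))}.
\]
In particular $X_{V_k(\g)}\cap\cN=\overline{\bd(\Os_k)}$.
\end{Co}

\begin{proof}
The simple subquotients of $V$ are $V$-modules. So the formula follows from Propositions \ref{Pro:upper} and \ref{Pro:lower}, Lemma \ref{Lem:types}(3) and Theorem \ref{Th:dual}(1). For $V_k(\g)$, use Theorem \ref{Th:cell} and \eqref{eq:top}.
\end{proof}

\section{Proof of Theorem \ref{Th:main}}\label{sec:proof}

\subsection{Reduction to a Levi subalgebra}
Let $x\in\g$. Say that a nonzero vector $v$ of a smooth module has \emph{type} $x$ if
\[
a(n)v=\delta_{n,1}(x|a)v\qquad\text{for all }a\in\g,\ n\ge1 .
\]
Here modules are not assumed to be graded. The next lemma and its proof also apply to semisimple $\g$.

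\begin{Lem}\label{Lem:type}
Let $V=V^k(\g)/I$. Then $x\in X_V$ if and only if some $V$-module contains a vector of type $x$.
\end{Lem}

\begin{proof}
Let $v$ have type $x$. Reordering shows that a product $a_1(m_1)\cdots a_r(m_r)$ with $\sum m_i\ge r$ kills $v$ unless all $m_i$ equal $1$. Hence $b_{(2n-1)}v=\bar b(x)v$ for every $b$ of degree $n$. If $v$ lies in a $V$-module, this gives $x\in X_V$.

Conversely, let $x\in X_V$. The full dual of $V$ is a module under $(a(n)\varphi)(b)=-\varphi(a(-n)b)$. The form $\varphi(b)=\bar b(-x)$ has type $x$ and generates a smooth submodule. The homogeneous components of $\varphi$ lie in the contragredient $V$-module, and they are killed by $\g[t]t^2$. A mode acts on all vectors killed by $\g[t]t^2$ through one and the same element of $U(\affg)$. So the modes of $I$ kill $\varphi$, and hence the submodule it generates.
\end{proof}

Let $\lv$ be a standard Levi subalgebra, with simple ideals $\lv_i$. Define levels $k_i$ by
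\[
(k_i+h_i^\vee)(~|~)_i=\kappa(~|~)|_{\lv_i},
\]
where $(~|~)_i$ is the normalized form of $\lv_i$. Put $V^k_\lv=\bigotimes_iV^{k_i}(\lv_i)$. The integers $u_\alpha$ for $\lv_i$ are the same as for $\g$.

Let $\mathfrak p^-\supset\lv$ be the parabolic subalgebra opposite to the standard one, and let $U$ be the big cell of $G/P^-$. Let $\mathcal A$ be the tensor product of the $\beta\gamma$-system on $U$ and the Heisenberg vertex algebra of $(\z(\lv),\kappa(~|~))$. The parabolic Wakimoto homomorphism \cite[Section 6.3]{Fre} is a map
\[
\iota:V^k(\g)\longrightarrow\mathcal A\otimes V^k_\lv
\]
that preserves degrees and $\h$-weights. The induced map of associated varieties, $\mu:T^*U\times\lv\to\g$, is the restriction of $G\times_{P^-}\mathfrak p^-\to\g$ to the big cell.

For $x\in\lv$, the map $\mu$ sends $(0,x)$ to $x$. It is \'etale at $(0,x)$ if $\ad x$ is invertible on $\g/\lv$. If $\iota$ descends to a map $V\to\mathcal A\otimes V'$ for a quotient $V'$ of $V^k_\lv$, then
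\begin{equation}\label{eq:wak}
\z(\lv)+X_{V'}\subset X_V .
\end{equation}

The next proposition is a converse. For semisimple points with maximal Levi centralizer, a criterion of this kind is proved in \cite{ADS} by a different method.

\begin{Pro}\label{Pro:levi}
Let $V$ be a quotient of $V^k(\g)$. Let $x=x_s+x_n$ be the Jordan decomposition of a point of $X_V$, and suppose that the centralizer of $x_s$ is $\lv$. Then $\iota$ descends to a map $V\to\mathcal A\otimes V'$ for some nonzero quotient $V'$ of $V^k_\lv$ with $x_n\in X_{V'}$.
\end{Pro}

\begin{proof}
Let $b$ run over the free generators of $\mathcal A\otimes V_\lv^k$. These are the $\gamma$'s, of weight $\Delta_b=0$, and the $\beta$'s and the currents of $\lv$, of weight $\Delta_b=1$. They are also coordinates on $T^*U\times\lv$. Define shifted modes by
\[
\zeta^{2\Delta_b}b(\zeta)=b(0,x)+\sum_{d\in\Z}b^{[d]}\zeta^d,\qquad
\zeta^2a(\zeta)=(x|a)+\sum_{d\in\Z}a^{[d]}\zeta^d\quad(a\in\g).
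\]
Let $\mathbb M$ be the $\mathcal A\otimes V^k_\lv$-module generated by a vector $v$ with the relations $b^{[d]}v=0$ for $d\le0$. The ordered monomials in the $b^{[d]}$, $d\ge1$, applied to $v$, form a basis of $\mathbb M$.

Give $b^{[d]}$ the \emph{order} $3d-1$. A commutator $[b_1^{[d]},b_2^{[d']}]$ is a combination of modes $b^{[d+d'-1]}$ and, when $d+d'\in\{1,2\}$, a scalar. So commutators strictly lower the order. It follows that a product of order $n$ sends $v$ to a combination of basis vectors of order at most $n$. In particular, each vector of $\mathbb M$ is killed by all products of sufficiently negative order.

The field $\iota(a)$ is the sum of the normally ordered polynomial $\mu^*a$ in the generators and of terms $R(\gamma)\partial\gamma$. Expanding $\mu^*a$ at $(0,x)$, we obtain on $\mathbb M$
\begin{equation}\label{eq:linear}
a^{[d]}=\ell(a)^{[d]}+(\text{products of order at most }3d-2),
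\end{equation}
where the sum is finite on each vector. Here $\ell$ is the transpose of the differential of $\mu$ at $(0,x)$. Since $\mu$ is \'etale there, $\ell$ is an isomorphism from $\g$ onto the span of the generators.

This has two consequences. First, $v$ has type $x$, and the ordered monomials in the $a^{[d]}$, $d\ge1$, applied to $v$, form a basis of $\mathbb M$. So $\mathbb M$ is the universal $V^k(\g)$-module generated by a vector of type $x$.

Second, every $V^k(\g)$-submodule $S\subset\mathbb M$ is stable under all products $\Pi$ of the $b^{[d]}$. Indeed, fix $v'\in S$. By \eqref{eq:linear}, $\Pi v'$ is congruent modulo $S$ to a finite combination of vectors $\Pi'v'$ with $\Pi'$ of smaller order. Iterating, we reach products that kill $v'$.

By Lemma \ref{Lem:type} and the first consequence, some nonzero quotient of $\mathbb M$ is a $V$-module. By the second, this quotient is a module over $\mathcal A\otimes V^k_\lv$. As $\mathcal A$ is an irreducible module over itself, the annihilator of the quotient has the form $\mathcal A\otimes I'$. Take $V'=V^k_\lv/I'$. The image of $v$ has type $x_n$ for $[\lv,\lv]$, so $x_n\in X_{V'}$ by Lemma \ref{Lem:type}.
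\end{proof}

\subsection{The cell module}
Let $\Gamma$ be the left cell of $w_\xi$. Then $[\Gamma]$ is the quotient of $\C\Omega$ by the span of the $C_w$, where $w$ runs over the labels outside $\Gamma$. It is finitely generated over $\C[Y]$. By Theorem \ref{Th:cell} and \eqref{eq:KT}, the numerator of every $V_k(\g)$-module in $\cO_1$ factors through $[\Gamma]$.

\begin{Lem}\label{Lem:Gamma}
Let $M$ be a simple $\bW$-module.
\begin{enumerate}
\item If $M$ is a subquotient of $[\Gamma]$, then $\Os(M)\ge\Os_k$. Equality holds if $M$ is a quotient.
\item If $\Os(M)\ge\Os_k$ and $M^{\bW_\xi}\ne0$, then $M$ is a quotient of $[\Gamma]$.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) The inequality follows from (L2) and Lemma \ref{Lem:act}. A quotient is generated by a $\bW_\xi$-invariant vector, so it is not killed by $C_{w_\xi}$. Then (L2) gives the reverse inequality.

(2) A label $w\notin\Gamma$ has $\Os(w)<\Os_k$ by (C1), so $C_wM=0$ by (L2). Hence the surjection $\C\bW C_{w_\xi}\to M$ defined by a nonzero invariant vector factors through $[\Gamma]$.
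\end{proof}

We apply Sections \ref{sec:cells}--\ref{sec:nilp} to each $\lv_i$ at level $k_i$, and take products over $i$. This gives a group $\bW_\lv=W(\lv)\ltimes Y_\lv\subset\bW$ and an orbit $\Os_{k,\lv}$ of $\lv^\sharp$. Since $\rho-\rho_\lv$ is orthogonal to the roots of $\lv$, the product of the sets $\Omega$ for the $\lv_i$ is identified with $\Omega_\lv=\bW_\lv\Lambda\subset\Omega$.

\begin{Pro}\label{Pro:sat}
Suppose that $\iota$ descends to a map $V_k(\g)\to\mathcal A\otimes V'$ with $V'\ne0$. Then $\Sat\Os_{k,\lv}=\Os_k$, and the set of nilpotent points of $X_{V'}$ is $\overline{\bd_\lv(\Os_{k,\lv})}$.
\end{Pro}

\begin{proof}
Let $z\in\bW_\lv$ be a label of $V'$, and let $Z$ be the set of labels $\ge_Lz$ in $\bW_\lv$. Let $[Z]$ be the quotient of $\C\Omega_\lv$ with basis $C_{z'}$, $z'\in Z$.

Let $N$ be a simple module with label in $Z$. The proof of Lemma \ref{Lem:up}, applied to each factor, shows that $N$ is a $V'$-module. So $\mathcal A\otimes N$ is a $V_k(\g)$-module. The character of $\mathcal A$ is the ratio of the characters of Verma modules for $\g$ and for $[\lv,\lv]$. Hence the numerator of $\mathcal A\otimes N$ is that of $N$, extended by zero from $\Omega_\lv$ to $\Omega$. It follows that the projection
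\[
\C\Omega\to\C\Omega_\lv\to[Z]
\]
factors through $[\Gamma]$.

Put $\bW'=W(\lv)\ltimes Y$. The translates of $\Omega_\lv$ by distinct elements of $Y/Y_\lv$ are disjoint. So the translates of the projection combine into a surjection of $\bW'$-modules
\begin{equation}\label{eq:surj}
[\Gamma]\twoheadrightarrow\Ind_{\bW_\lv}^{\bW'}[Z].
\end{equation}

We claim that every simple subquotient $M'$ of $[Z]$ satisfies
\begin{equation}\label{eq:satM}
\Sat\Os(M')\ge\Os_k,\quad\text{with equality if $M'$ is a quotient of $[Z]$.}
\end{equation}
Choose a simple quotient $M''$ of $\Ind_{\bW_\lv}^{\bW'}M'$. We may twist it by any character of the lattice $Y/Y_\lv$. So we may assume that its weights $\chi$ satisfy $\chi(\alpha^\sharp)\ne1$ for all roots $\alpha$ outside $\lv$. Then $\g_\chi^\sharp\subset\lv^\sharp$. By the definition of $\Os(M)$, every simple $\bW$-module $M$ that contains $M''$ has $\Os(M)=\Sat\Os(M')$.

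By \eqref{eq:surj}, $M''$ is a $\bW'$-subquotient of $[\Gamma]$. It is killed by a maximal ideal $\mathfrak n$ of the central subalgebra $\C[Y]^W$. By the Artin--Rees lemma, it is a subquotient of the finite-dimensional module $[\Gamma]/\mathfrak n^j[\Gamma]$ for large $j$. So $M$ can be chosen to be a subquotient of $[\Gamma]$.

If $M'$ is a quotient of $[Z]$, Frobenius reciprocity gives a nonzero map from $[\Gamma]$ to $\Ind_{\bW'}^\bW M''$. The latter is semisimple, since it is semisimple over $Y$. So $M$ can be chosen to be a quotient of $[\Gamma]$. Now \eqref{eq:satM} follows from Lemma \ref{Lem:Gamma}(1).

Among the labels of $V'$ is that of its simple quotient. For this label, $[Z]$ is the analogue of $[\Gamma]$ for $\lv$, by Theorem \ref{Th:cell}. Take a simple quotient $M'$ of it. Then \eqref{eq:satM} and Lemma \ref{Lem:Gamma}(1) for $\lv$ give $\Sat\Os_{k,\lv}=\Os_k$.

Now let $z$ be any label of $V'$. Choose $w\sim_{LR}z$ in a finite standard parabolic subgroup of $\bW_\lv$. By Lemma \ref{Lem:act}, $[Z]$ contains an irreducible representation $\phi$ of this subgroup with $C_w\phi\ne0$. Let $M'$ be a simple quotient of the submodule generated by $\phi$. Then $C_wM'\ne0$, so $\Os(M')\le\Os(z)\le\Os_{k,\lv}$.

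By \eqref{eq:satM}, all three orbits have saturation $\Os_k$. The orbits of $\lv^\sharp$ in $\Os_k\cap\lv^\sharp$ are closed in that intersection \cite{Ri}. Hence $\Os(z)=\Os_{k,\lv}$.

Every label of the image of $V^{k_i}(\lv_i)$ in $V'$ is a component of a label of $V'$. Applying Corollary \ref{Co:nilp} to these images shows that the nilpotent points of $X_{V'}$ lie in $\overline{\bd_\lv(\Os_{k,\lv})}$. Applying it to the factors of the quotient $\bigotimes_iV_{k_i}(\lv_i)$ of $V'$ gives the reverse inclusion.
\end{proof}

From now on $(\m^\sharp,\Os_\m)$ is as in Theorem \ref{Th:main}.

\begin{Lem}\label{Lem:growth}
One has $\dim(X_{V_k(\g)}\cap\h)\ge\dim\z(\m)$.
\end{Lem}

\begin{proof}
Put $r=\dim\z(\m)$, and take $e\in\Os_\m$. The characters $\chi$ of $Y/Y_\m$ form a torus of dimension $r$. Consider the semisimple modules
\[
E_\chi=\Ind_{W(\m)\ltimes Y}^{\bW}\bigl(\chi\otimes H^*(\cB_e^{\m^\sharp})\otimes\sgn\bigr).
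\]
The dimension of $E_\chi^{\bW_\xi}$ is continuous in $\chi$, hence constant. It is positive at $\chi=1$, because $E_1$ contains $\Spr(\Os_k)\otimes\sgn$ by (S1), and $\Spr(\Os_k)=j_{\bW_\xi}^W\sgn$.

For generic $\chi$ we have $\g_\chi^\sharp=\m^\sharp$. By (S1), every simple summand $M$ of $E_\chi$ then has the weight $\chi$ and satisfies $\Os(M)\ge\Os_k$. By Lemma \ref{Lem:Gamma}(2), one of these summands is a quotient of $[\Gamma]$. Thus the support of the $\C[Y]$-module $[\Gamma]$ has dimension at least $r$.

Consequently the images in $[\Gamma]$ of the $\nu\in\Omega$ with $|\bar\nu|\le R$ span a space of dimension at least $cR^r$, for some $c>0$ and all large $R$. If $z\le w$ in the Bruhat order, then $(z\xi)(D)\ge(w\xi)(D)$, so $|\overline{z\xi}|\le|\overline{w\xi}|$ by \eqref{eq:norm}. Hence this space has the basis
\[
\{C_w\mid w\in\Gamma,\ |\overline{w\xi}|\le R\}.
\]

The weights $\overline{w\xi}$, $w\in\Gamma$, are distinct points of the weight lattice. A variety of dimension less than $r$ contains only $O(R^{r-1})$ lattice points of norm at most $R$. So the Zariski closure of these weights has dimension at least $r$. We conclude by Theorem \ref{Th:cell} and Lemma \ref{Lem:symbol}.
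\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:main}]
The formula for the nilpotent part is in Corollary \ref{Co:nilp}. Put
\[
X=X_{V_k(\g)},\qquad\mathbb X=\overline{G\cdot\bigl(\z(\m)+\bd_\m(\Os_\m)\bigr)}.
\]
By the Bala--Carter theorem, the pair $(\m^\sharp,\Os_\m)$ is unique up to $W$-conjugacy. So $\mathbb X$ does not depend on its choice.

Let $x\in X$. After conjugation, the centralizer $\lv$ of $x_s$ is standard. Propositions \ref{Pro:levi} and \ref{Pro:sat}, together with \eqref{eq:wak}, give
\begin{equation}\label{eq:final}
\Sat\Os_{k,\lv}=\Os_k,\qquad
x\in\z(\lv)+\overline{\bd_\lv(\Os_{k,\lv})}\subset X .
\end{equation}
By the first equality we may choose $\m\subset\lv$ and $\Os_\m\subset\Os_{k,\lv}$. Theorem \ref{Th:dual}(2) for $\lv$ then gives $\bd_\lv(\Os_{k,\lv})=\Ind_\m^\lv\bd_\m(\Os_\m)$. The sum of $\z(\lv)$ and the closure of this induced orbit lies in $\mathbb X$ \cite{Bor}. Thus $X\subset\mathbb X$.

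The space $\h$ is a finite union of strata on which the centralizer is constant. So Lemma \ref{Lem:growth} provides $x\in X\cap\h$ whose centralizer $\lv$ satisfies $\dim\z(\lv)\ge\dim\z(\m)$. We may assume that $\lv$ is standard. Applied to this $x$, the preceding paragraph gives $\m=\lv$ and $\Os_\m=\Os_{k,\lv}$. The inclusion in \eqref{eq:final} now yields $\mathbb X\subset X$.

Finally, $\mathbb X$ is irreducible. At the remaining levels the associated variety is $\g$ or $\cN$, which are also irreducible.
\end{proof}

\section{Minimal orbit closures and lisse minimal $W$-algebras}\label{sec:min}

We use the following results of \cite{Ar1,Ar3}, collected in \cite[Theorem 6.1]{AM1}. The functor $H_{f_\theta}$ is exact. It kills the simple module of highest weight $\lambda$ if $\lambda(\alpha_0^\vee)\in\Z_{\ge0}$, and sends it to a simple module otherwise. For a quotient $V$ of $V^k(\g)$, the associated variety of $H_{f_\theta}(V)$ is $X_V\cap\mathcal S_{min}$, where $\mathcal S_{min}$ is the Slodowy slice at $f_\theta$.

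For $x\ne0$, the closure of $\C^*G\cdot x$ contains $f_\theta$. So $\C^*G\cdot x$ meets the open set $G\cdot\mathcal S_{min}$. It follows that
\begin{equation}\label{eq:lisse}
H_{f_\theta}(V)\text{ is nonzero and lisse}\iff X_V=\overline{\OO_{min}} .
\end{equation}

\begin{proof}[Proof of Theorem \ref{Th:min}]
Suppose first that $k\notin\Z_{\ge0}$. Then $H_{f_\theta}(V_k(\g))=\W_k(\g,f_\theta)$. By \eqref{eq:lisse}, this algebra is lisse if and only if $X_{V_k(\g)}=\overline{\OO_{min}}$. Outside types $A$ and $G_2$, assertion (2) therefore follows from \cite[Theorem 7.1]{AM1}.

Let $\g=\mathfrak{sl}_n$. At the critical level the variety is $\cN$, which equals $\overline{\OO_{min}}$ only for $n=2$. At other levels, Theorem \ref{Th:main} shows that it lies in $\cN$ only if $\kappa=p/u>0$ and $\Os_k$ is regular. This means that $\Delta_k=\emptyset$, that is, $p\ge n$. So $k$ is admissible, and $X_{V_k(\g)}=\{x\in\cN\mid x^u=0\}$ \cite{Ar3}. This set is $\overline{\OO_{min}}$ exactly when $n=2$ and $u\ge2$, or $n=3$ and $u=2$.

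Let $\g$ be of type $G_2$. If $\W_k(\g,f_\theta)$ is lisse, then $3k+5\in\Z_{\ge0}$ \cite[Lemmas 7.4 and 7.5]{AM1}. The non-integral solutions are the admissible levels with denominator $3$, where the variety is $\overline{\OO_{min}}$ \cite{Ar3}. The only other solution outside $\Z_{\ge0}$ is $k=-1$, for which $\kappa=3$. The values of $(\rho|\alpha)$ on the positive roots are
\[
\tfrac13,\ 1,\ \tfrac43,\ \tfrac53,\ 2,\ 3 .
\]
So $\Delta_k=\{\pm\theta\}$ and $\Os_k$ is subregular. In type $G_2$ the subregular orbit is distinguished and is its own Barbasch--Vogan dual. Hence $X_{V_{-1}(\g)}$ has dimension $10$, whereas $\dim\OO_{min}=6$.

Now let $k\in\Z_{\ge0}$. Then $X_{V_k(\g)}=\{0\}$, so only assertion (1) remains. Here $\xi=\Lambda$ is regular. The maximal submodule of $V^k(\g)$ is a highest weight module with simple quotient $L[s_0\xi]$. So $V^k(\g)$ has a quotient $V$ of length two, with labels $1$ and $s_0$. Its reduction $H_{f_\theta}(V)=H_{f_\theta}(L[s_0\xi])$ is simple, and hence equals $\W_k(\g,f_\theta)$. By \eqref{eq:lisse}, it suffices to show that $X_V\ne\overline{\OO_{min}}$.

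In type $G_2$, the orbit $\Os(s_0)$ is subregular. So $X_V$ contains the subregular orbit, by Corollary \ref{Co:nilp}.

In type $A_l$, the left cell of $s_0$ contains all the elements $s_j\cdots s_1s_0$, $j\ge0$, with indices read modulo $l+1$. It is therefore infinite. By Lemmas \ref{Lem:up} and \ref{Lem:symbol}, $X_V\cap\h$ has positive dimension. Thus $X_V\not\subset\cN$.
\end{proof}

\end{document}
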